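\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}

\begin{document}

\title{\bf Set Values for Repeated Games with Private Strategies:\\ a Folk Theorem without Pairwise Identifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
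\maketitle

\begin{abstract}
This paper studies the set of equilibrium values of a discounted repeated game with a noisy public signal. If the signal cannot tell the deviations of different players apart, equilibria in public strategies may stay inefficient however patient the players are. We show that this obstruction disappears when strategies may depend on the players' own past actions. Suppose that each player, taken separately, can be given strict incentives at each pure action profile. Then the folk theorem with Nash threats holds for any number of players, with no communication, mediator, side payments or public randomization. We prove it in two models: (i) finitely many signals with full support; and (ii) Brownian signals with frequent actions, under a generic condition that excludes certain ties. In the second model the required patience does not depend on the period length. In particular, $N$ partners who observe only success or failure can approach efficiency, and Cournot firms with finitely many output levels can collude even if they adjust production arbitrarily fast. The proof applies dynamic programming to blocks of periods, in which one player runs a secret lottery and tests another player with a score that the latter cannot predict.
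\end{abstract}

\noindent{\bf MSC2020.} 91A20, 91A27, 91A06, 91A25

\vspace{2mm}
\noindent{\bf Keywords.} Repeated games, imperfect public monitoring, private strategies, set values, dynamic programming principle, folk theorem, frequent actions

\section{Introduction}

We consider discounted repeated games in which every player observes her own actions and a noisy public signal, and nothing else. The folk theorem of Fudenberg-Levine-Maskin \cite{FLM} for such games needs \emph{pairwise identifiability}: deviations by two different players must have statistically different effects. This condition fails in basic applications, such as a partnership whose success depends on the total effort, or an oligopoly whose price depends on the total output. For public strategies, which depend on past signals only, the conclusion may then fail too. This was shown by Radner-Myerson-Maskin \cite{RMM}, and, for frequent actions and Brownian noise, by Sannikov-Skrzypacz \cite{SS1,SS2}.

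Kandori-Obara \cite{KO} found that private strategies can do better, and can even be efficient in certain two player partnerships. How far this goes has, to our knowledge, remained open for more than two players, and for any number of players when actions are frequent. We show that pairwise identifiability can be dropped altogether. Let $\V(r,\D)$ be the set of equilibrium values at discount rate $r$ and period length $\D$. Let $\W$ be the set of feasible payoffs that dominate a convex combination of static Nash payoffs. If each player separately can be given strict incentives, then
\begin{equation}\label{main}
\mbox{every compact subset of ${\rm int}\,\W$ is contained in $\V(r,\D)$ when $r$ is small.}
\end{equation}
We prove this in two models:
\begin{itemize}
\item finitely many signals with full support, and $\D=1$ (Theorem \ref{thm-finite});
\item Brownian signals, uniformly over all small $\D$, under an additional condition excluding ties (Theorem \ref{thm-Brown}).
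\end{itemize}

The set $\V(r,\D)$ is analogous to the set values of \.{I}\c{s}eri-Zhang \cite{IZ}, see also Feinstein-Rudloff-Zhang \cite{FRZ}. Three points of \cite{IZ} have parallels here. First, the object that satisfies a dynamic programming principle is the set of values, not an individual equilibrium. For public strategies in repeated games this goes back to Abreu-Pearce-Stacchetti \cite{APS}. Second, the set depends on the class of admissible controls, and both the principle and the limit theorem require a suitable class. We use strategies that are private inside a block of periods and forget all private information at its end. Third, \cite[Section 4.2]{IZ} represents a relaxed control globally, as one lottery over pure controls drawn in advance. A similar lottery is what lets our construction survive the limit $\D\to0$, see Remark \ref{rem-global}.

The mechanism is as follows. Fix Pareto weights. All players but one, say $j$, receive incentives through transfers of continuation value, and $j$ balances the budget. A second player $k$ is kept indifferent, and secretly replaces her action $a_k$ by another action $b$ with a small probability $\eta$. Let $\theta$ be her choice, and let $L$ be the likelihood ratio of the signals under $b$ against $a_k$. The score
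\begin{equation}\label{introscore}
L\,\1_{\{\theta=a_k\}}-\frac{1-\eta}{\eta}\,\1_{\{\theta=b\}}
\end{equation}
has conditional mean zero given everything that an obedient player $j$ observes. Ex ante, however, it responds to those deviations of $j$ that resemble a deviation of $k$, and these are the ones that transfers cannot deter. Many such scores can therefore be multiplied into a single fine, whose cost per period is negligible. Finally, $k$ conveys the size of the fine through her actions, in a way that nobody wishes to disturb.

Several ingredients have a history. That one punishment can serve many periods, provided its status is hidden, is due to Abreu-Milgrom-Pearce \cite{AMP}. It was combined with communication by Compte \cite{Compte} and Kandori-Matsushima \cite{KM}. Scores that the tested player cannot predict appear in Obara \cite{Obara}, Fong-Gossner-H\"orner-Sannikov \cite{FGHS}, and Chan-Zhang \cite{CZ1,CZ2}. Secret testing by an indifferent player is the idea of \cite{KO}, and the geometric argument of Section \ref{sect-DPP} is that of \cite{FLM} and Fudenberg-Levine \cite{FL}. Efficiency without pairwise identifiability is known when further instruments are available: communication in Kandori \cite{Kandori}, a mediator in Rahman-Obara \cite{RO} and, for frequent actions, in Rahman \cite{Rahman}, and reports with side payments in \cite{CZ1,CZ2}. We use none of these.

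The closest result without such instruments is Sugaya's folk theorem \cite{Sugaya}. It treats two players and a fixed private monitoring structure satisfying rank conditions, and it has minmax threats. We understand it to cover public signals as well, so we claim no novelty for Theorem \ref{thm-finite} when there are two players and its conditions hold. Theorem \ref{thm-finite} allows any number of players and needs no rank condition. Theorem \ref{thm-Brown} does not follow from a result for fixed monitoring, since the information per period vanishes with $\D$. Folk theorems in that regime, such as those of Bernard-Frei \cite{BF} and Sugaya-Wolitzky \cite{SW}, use public strategies and conditions that separate the players' deviations.

Our results have two limits. The threat points are static Nash payoffs, and Example \ref{eg-minmax} shows that for three players they cannot be replaced by minmax payoffs. Also, the action sets are finite, so the Cournot model of \cite{SS1} is covered only after quantities are restricted to a grid.

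Section \ref{sect-setting} sets up the game and reduces \eqref{main} to a statement about blocks. Section \ref{sect-hidden} builds blocks out of two components, tests and reports. These are constructed for finitely many signals in Section \ref{sect-finite} and for Brownian signals in Section \ref{sect-Brown}. The Appendix contains the examples and one technical proof.

\section{Repeated games with private strategies}\label{sect-setting}

\subsection{The basic setting}

There are $N\ge2$ players. Player $i$ has a finite action set $A_i$ with at least two elements. Put $A:=\prod_iA_i$, and let $g:A\to\R^N$ be the expected stage payoff. A period has length $\D$, the discount rate is $r\in(0,1]$, and $\delta:=e^{-r\D}$. In period $t=0,1,\dots$ a profile $\ba_t\in A$ is played, and a public signal $y_t\in\Y$ is drawn from the law $p_{\ba_t}$. We study two models.
\begin{itemize}
\item[(F)] $\D=1$, $\Y$ is finite, and $p_a(y)>0$ for all $a,y$. Here we put $\mu(a):=p_a\in\R^\Y$.
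\item[(B)] $\Y=\R^d$, and $p_a$ is Gaussian with mean $\D\mu(a)$ and covariance $\D I_d$, for a given $\mu:A\to\R^d$.
\end{itemize}
A strategy $\si_i$ chooses the action of player $i$ as a Borel function of her past actions, the past signals, and a private random variable. These variables are independent across players. We define
\[
J(\si):=(1-\delta)\,\E^\si\Big[\sum_{t\ge0}\delta^tg(\ba_t)\Big],\qquad
\V(r,\D):=\big\{J(\si):\ \si\mbox{ is a Nash equilibrium}\big\}.
\]
In the terminology of \cite{IZ} this is a raw set value, since the equilibria are exact. Let $\mathcal N$ be the set of payoffs of the mixed Nash equilibria of the stage game, and let
\[
\W:=\big\{v\in{\rm co}\,g(A):\ v\ge v^0\mbox{ coordinatewise for some }v^0\in{\rm co}\,\mathcal N\big\}.
\]
The following condition is in force throughout.

\begin{assum}\label{assum-enf}
For every $a\in A$ and every $i$ there is a vector $\beta_i(a)$ such that $a_i$ is the unique maximizer of $b\mapsto g_i(b,a_{-i})+\beta_i(a)\cdot\mu(b,a_{-i})$ over $A_i$.
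\end{assum}

\begin{rem}\label{rem-basic}
(i) The assumption concerns one player at a time. It holds for every $g$ under individual full rank, that is, when the points $\mu(b,a_{-i})$, $b\in A_i$, are always affinely independent. In model (F) this is generic when $|\Y|\ge\max_i|A_i|$, whereas pairwise full rank requires $|\Y|\ge|A_i|+|A_j|-1$. The assumption can also hold with a scalar signal and many actions, see Example \ref{eg-Cournot}.

(ii) If $a$ and $a'$ differ in exactly one coordinate $i$, then $\mu(a)\ne\mu(a')$. Otherwise the assumption would give both $g_i(a)>g_i(a')$ and $g_i(a')>g_i(a)$.

(iii) The laws $p_a$ are equivalent, so no player can ever be sure that another has deviated. In model (F) it is then well known that every Nash equilibrium has the same outcome as a sequential equilibrium, see \cite{KM,Sekiguchi}.
\end{rem}

The phrase \emph{for small $(r,\D)$} means for all $r\le r_0$ in model (F), and for all $r\le r_0$ and $\D\le\D_0$ in model (B), where $r_0,\D_0$ are positive constants. No constant in this paper depends on $(r,\D)$.

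\subsection{The dynamic programming principle}\label{sect-DPP}

Put $\omega_t:=\D\delta^t$ and $S_T:=\sum_{t<T}\omega_t$. A \emph{block} $(T,x)$ consists of a number of periods $T$ and a bounded Borel \emph{transfer} $x:\Y^T\to\R^N$. It defines a $T$-period game with the information structure above and the payoffs
\[
U(\si):=\E^\si\Big[\sum_{t<T}\omega_tg(\ba_t)+x(y_0,\dots,y_{T-1})\Big].
\]
Transfers will be realized as changes in the continuation value.

\begin{defn}
Let $\la\in\R^N$ be a unit vector. A number $\ell$ is \emph{attainable in direction $\la$} if there is a constant $C$ with the following property. For small $(r,\D)$ there is a block with $1\le T\D\le C$ and $|x|\le C$, which has a Nash equilibrium $\si$ such that
\[
\la\cdot U(\si)-\sup\la\cdot x\ \ge\ \ell S_T.
\]
\end{defn}

\begin{prop}\label{prop-DPP}
Suppose that, for each unit vector $\la$ with at least one positive coordinate, every $\ell<\max_{a}\la\cdot g(a)$ is attainable in direction $\la$. Then every compact subset of ${\rm int}\,\W$ is contained in $\V(r,\D)$ for small $(r,\D)$.
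\end{prop}

\begin{proof}
It suffices to treat a closed ball $W\subset{\rm int}\,\W$, with center $v$ and radius $\rho>0$.

{\it Step 1.} In every direction $\la$, some $\ell>\max_{w\in W}\la\cdot w$ is attainable. If $\la$ has a positive coordinate, this follows from the hypothesis. If $\la\le0$, then $\max_{w\in W}\la\cdot w<\max_{v^0\in\mathcal N}\la\cdot v^0$. The right side is attained by repeating a static equilibrium for $\lceil1/\D\rceil$ periods with $x=0$.

{\it Step 2.} Take the corresponding block and equilibrium. For $w\in W$ define
\[
w':=w+\e z,\qquad\mbox{where}\quad z:=x-U(\si)+S_Tw,\quad\e:=\frac{1-\delta}{\D}\,\delta^{-T}\le re^{Cr}.
\]
Since $\frac{1-\delta}{\D}S_T=1-\delta^T$, every profile $\tilde\si$ in the block satisfies
\begin{equation}\label{decomp}
\E^{\tilde\si}\Big[(1-\delta)\sum_{t<T}\delta^tg(\ba_t)+\delta^Tw'\Big]=w+\frac{1-\delta}{\D}\big[U(\tilde\si)-U(\si)\big].
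\end{equation}
For small $r$ we have $S_T\ge1/2$. Hence $|z|\le C'$ and $\la\cdot z\le-2c$ for some constants $C',c>0$. It follows that $\la'\cdot z\le-c$ for all unit vectors $\la'$ with $|\la'-\la|<c/C'$. If $w=v+s\la'$ with $0\le s\le\rho$, then
\[
|w'-v|^2\le s^2-2\e sc+\e^2C'^2\le\rho^2
\]
for small $r$, as one sees by treating $s\ge\rho/2$ and $s<\rho/2$ separately. Finitely many of these neighborhoods cover the unit sphere. So for small $(r,\D)$ we can assign to each $w\in W$, in a Borel way, one of finitely many blocks for which $w'\in W$ whatever the signals are.

{\it Step 3.} Start from $w\in W$, play the equilibrium of the assigned block, replace $w$ by $w'$, and repeat. In each new block the players use fresh randomness and ignore their earlier actions. Conditionally on the whole past, any strategy of player $i$ induces a strategy in the current block, played against $\si_{-i}$. By \eqref{decomp} her expected payoff from the block, plus $\delta^Tw_i'$, is at most $w_i$, with equality if she conforms. We iterate and use that $W$ is bounded. This shows that the profile is a Nash equilibrium with value $w$.
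\end{proof}

\section{Blocks with a hidden fine}\label{sect-hidden}

In this section we fix a unit vector $\la$ and two players $j\ne k$ with $\la_j>0$. Player $k$ will test player $j$.

\subsection{Tests and reports}

Let $e_1,\dots,e_N$ be the standard basis of $\R^N$. Put $z^j:=e_j$, and $z^i:=e_i+e_j/\la_j$ for $i\ne j,k$. Let $\mathcal C$ be the convex cone generated by these $N-1$ linearly independent vectors. Note that
\begin{equation}\label{zi}
z^i\ge0,\qquad z^i_k=0,\qquad0\le\la\cdot z^i\le2.
\end{equation}

In a test, player $k$ privately draws a variable $\theta$ with finitely many values at the start of a block. We pretend for the moment that the other players can be charged amounts that depend on $\theta$.

\begin{defn}\label{defn-test}
We say that \emph{tests of level $\ell$ exist} if there is a constant $C$ such that, for small $(r,\D)$, there are a block $(T,x)$, a profile $\si$ which includes the draw of $\theta$, a \emph{charge} $\pi\in\mathcal C$ and a \emph{score} $\zeta\in\R$ as follows. Both $\pi$ and $\zeta$ are functions of $\theta$ and the signals. We have $C^{-1}\le T\D\le C$ and $|x|,|\pi|,|\zeta|\le C$. With $V(\tilde\si):=U(\tilde\si)-\E^{\tilde\si}[\pi]$:
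\begin{itemize}
\item[(T1)] For each $i\ne j$, the strategy $\si_i$ maximizes $V_i(\cdot,\si_{-i})$. Here $V_k=U_k$.
\item[(T2)] Let $\phi$ be the conditional expectation of $\zeta$ given the actions of $j$ and the signals. Then $\phi=0$ a.s.\ under $\si$, and for every $\tilde\si=(\tilde\si_j,\si_{-j})$,
\[
V_j(\tilde\si)-\E^{\tilde\si}[\zeta]+C^{-1}\E^{\tilde\si}[\phi^2]\le V_j(\si).
\]
\item[(T3)] $\la\cdot V(\si)-\sup\la\cdot x\ge\ell S_T$.
\end{itemize}
\end{defn}

By Bayes' formula, $\phi$ is the same function of the history of $j$ for every $\tilde\si_j$. So it is enough to check (T2) for pure strategies.

A report lets player $k$ send one noisy bit.

\begin{defn}\label{defn-report}
We say that \emph{player $k$ can report} if for each $\e>0$ there is a constant $C_\e$ such that the following holds for small $(r,\D)$. There are a block $(T',x')$, strategies $\si_k^0,\si_k^1,\si'_{-k}$, and a function $\Phi\ge0$ of the signals, with $T'\D,|x'|,\Phi\le C_\e$. Writing $\si^\iota:=(\si_k^\iota,\si'_{-k})$ for $\iota=0,1$, we have:
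\begin{itemize}
\item[(R1)] Both $\si^0$ and $\si^1$ are Nash equilibria of the block.
\item[(R2)] No player $i\ne k$ can lower the expectation of $\Phi$ by deviating from $\si^0$ or from $\si^1$.
\item[(R3)] $\E^{\si^0}[\Phi]\le\e$ and $\E^{\si^1}[\Phi]=\E^{\si^0}[\Phi]+1$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm-link}
Suppose that tests of level $\ell$ exist and that player $k$ can report. Then every $\ell'<\ell$ is attainable in direction $\la$.
\end{thm}

\begin{proof}
We shall choose $\gamma>0$, then $\e>0$, and then an integer $n$ with $\Lambda:=\gamma n\ge2C$.

{\it Step 1. The block.} The players first play $n$ tests in succession, each with fresh randomness. Put $d_l:=\delta^{(l-1)T}$, and let $\theta_l,\pi_l,\zeta_l,\phi_l$ refer to the $l$-th test. Player $k$ then computes
\begin{equation}\label{Pi}
\Pi:=\sum_{l=1}^nd_l\pi_l+\Lambda\prod_{l=1}^n\Big(1+\frac{d_l\zeta_l}{\Lambda}\Big)e_j\ \in\ \mathcal C.
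\end{equation}
We have $|\Pi|\le n(C+\gamma e^{C/\gamma})$. Hence
\[
\Pi=nF\sum_{i\ne k}u_iz^i,\qquad0\le u_i\le\tfrac12,
\]
with a constant $F$ that depends on $\gamma$ but not on $n$ or $\e$.

Next, for each $i\ne k$, a pair of consecutive reports is played. Player $k$ uses $\si^1_k$ with probability $u_i$ in the first report and with probability $\delta^{-T'}(\frac12-u_i)$ in the second. Otherwise she uses $\si_k^0$. The second number lies in $[0,1]$ for small $r$. She draws all these bits right after the tests. Let $\Phi_i$ be the value of $\Phi$ in the first report of pair $i$.

The transfer $\hat x$ of the whole block is the sum of the transfers of its parts, each discounted to the start of the block, minus the fine
\begin{equation}\label{fine}
nF\sum_{i\ne k}\Phi_iz^i.
\end{equation}
Thus $\hat x$ depends on the signals only. Denote the resulting profile by $\hat\si$, the payoff by $\hat U$, and the length by $\hat T$.

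{\it Step 2. Incentives during the reports.} By \eqref{zi}, player $k$ pays no part of \eqref{fine}. By (R1) both of her strategies are best replies. So she conforms, and her payoff from the reports does not depend on the tests.

Consider any other player. By (R1), (R2) and $z^i\ge0$, she would conform in every report even if she were told all the bits. Hence conforming is optimal after any history of the tests. Let $U^\iota$ be the payoff vector of a report under $\si^\iota$. Evaluated at its start, pair $i$ yields
\[
U^0+u_i(U^1-U^0)+\delta^{T'}\Big[U^0+\delta^{-T'}\big(\tfrac12-u_i\big)(U^1-U^0)\Big],
\]
which does not depend on $u_i$. By (R3), the conditional expectation of \eqref{fine} given the tests is $\Pi+nF\,\E^{\si^0}[\Phi]\sum_{i\neq k}z^i$. Therefore, up to a constant vector, the reports amount to charging $\Pi$ at the end of the tests.

{\it Step 3. Incentives during the tests.} For $i\ne j$ the payoff is now a sum over the tests, and conforming is optimal by (T1).

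Let player $j$ use any strategy. Her opponents act independently in different tests, so the likelihood of her history factorizes over the tests. Given her history $\mathcal H$ at the end of the tests, the variables $\theta_1,\dots,\theta_n$ are therefore independent, and $\E[\zeta_l\,|\,\mathcal H]=\phi_l$. We have $e^s\ge1+s$, and $\log(1+s)\ge s-s^2$ for $|s|\le\frac12$. Hence
\begin{equation}\label{product}
\E\Big[\Lambda\prod_l\Big(1+\frac{d_l\zeta_l}\Lambda\Big)\,\Big|\,\mathcal H\Big]
=\Lambda\prod_l\Big(1+\frac{d_l\phi_l}\Lambda\Big)
\ge\Lambda+\sum_ld_l\Big(\phi_l-\frac{\phi_l^2}{\Lambda}\Big).
\end{equation}
Apply (T2) to each test, conditionally on the earlier ones. Since $\Lambda\ge C$, the payoff of $j$ from the tests, net of $\Pi_j$, is at most $\sum_ld_lV_j(\si)-\Lambda$. If she conforms, every $\phi_l$ vanishes and this bound is attained. So $\hat\si$ is a Nash equilibrium.

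{\it Step 4. The level.} By \eqref{zi}, the fine \eqref{fine} never increases $\la\cdot\hat x$. Also $\sum_ld_lS_T=S_{nT}$. Thus (T3) and Steps 2 and 3 give
\[
\la\cdot\hat U(\hat\si)-\sup\la\cdot\hat x\ \ge\ \ell S_{\hat T}-\gamma n-2NF\e n-C'_\e,
\]
where $C'_\e$ accounts for the $2(N-1)$ reports and does not depend on $n$. For fixed $n$ and small $r$ we have $S_{\hat T}\ge n/(2C)$. Choose $\gamma$, then $\e$, then $n\ge C$, so that each of the last three terms is at most $(\ell-\ell')n/(6C)$. For these choices $\hat T\D$ and $\hat x$ are bounded uniformly in $(r,\D)$. Hence $\ell'$ is attainable.
\end{proof}

\subsection{Two static lemmas}

The first lemma splits the budget deficit into a part that player $k$ can absorb and a part that her lottery can test. Fix $a\in A$. In model (B), let $H:=\R^d$ with the usual inner product, and $\nu(a'):=\mu(a')-\mu(a)$. In model (F), let $H:=\R^\Y$ with $\langle f,f'\rangle:=\sum_yp_a(y)f(y)f'(y)$, and $\nu(a'):=p_{a'}/p_a-1$. In both cases
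\[
\langle\beta,\nu(a')\rangle=\beta\cdot\mu(a')-\beta\cdot\mu(a).
\]
For $b\in A_k$ we write $a^b:=(b,a_{-k})$.

\begin{lem}\label{lem-split}
Suppose that either $\la_k\ne0$, or $\la=e_j$ and $a_j$ is the unique static best reply to $a_{-j}$. Then there are $\beta_1,\dots,\beta_N\in H$, a set $D\subset A_k\setminus\{a_k\}$ and real numbers $(c_b)_{b\in D}$ such that:
\begin{itemize}
\item[(i)] for $i\ne k$, $a_i$ is the unique maximizer of $g_i(\cdot,a_{-i})+\langle\beta_i,\nu(\cdot,a_{-i})\rangle$;
\item[(ii)] $a_k$ and all $b\in D$ maximize $g_k(\cdot,a_{-k})+\langle\beta_k,\nu(\cdot,a_{-k})\rangle$;
\item[(iii)] $\sum_i\la_i\beta_i=\la_ju$, where $u:=\sum_{b\in D}c_b\nu(a^b)$.
\end{itemize}
\end{lem}

\begin{proof}
In the second case take $\beta_j:=0$, $\beta_i:=\beta_i(a)$ for $i\ne j$, and $D:=\emptyset$.

Now let $\la_k\ne0$. Take $\beta_i:=\beta_i(a)$ for $i\ne k$. Let $H_k$ be the span of the vectors $\nu(a^b)$, $b\in A_k$. The polyhedron
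\[
\big\{\beta\in H_k:\ g_k(a^b)+\langle\beta,\nu(a^b)\rangle\le g_k(a)\mbox{ for all }b\ne a_k\big\}
\]
contains the projection of $\beta_k(a)$ onto $H_k$, and it contains no line. So it has a vertex $\beta^0$. Let $D$ be the set of constraints that are tight at $\beta^0$. Then the vectors $\nu(a^b)$, $b\in D$, span $H_k$. Write
\[
\sum_{i\ne k}\la_i\beta_i+\la_k\beta^0=\la_ju+u',\qquad u\in H_k,\quad u'\perp H_k,
\]
and put $\beta_k:=\beta^0-u'/\la_k$. This gives (iii), and (ii) holds because $u'\perp H_k$.
\end{proof}

The second lemma provides the actions used in reports. Functions on $A$ are extended to mixed actions by taking expectations.

\begin{lem}\label{lem-channel}
Let $m:A\to[-C,C]$, and suppose that every unilateral deviation from $a^*\in A$ raises $m$ by at least $1/C$. Then there are a mixed action $\alpha^1$ of player $k$ and numbers $\kappa_1,\dots,\kappa_N$ such that, with $\alpha^0:=a_k^*$ and for $\iota=0,1$:
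\begin{itemize}
\item[(i)] $(\alpha^\iota,a^*_{-k})$ is a Nash equilibrium of the static game with payoffs $g_i-\kappa_im$;
\item[(ii)] no player $i\ne k$ can lower $m$ by deviating from $(\alpha^\iota,a^*_{-k})$;
\item[(iii)] $m(\alpha^1,a^*_{-k})\ge m(a^*)+1/C'$, and $|\kappa_i|\le C'$ for all $i$.
\end{itemize}
The constant $C'$ depends only on $C$ and $g$.
\end{lem}

\begin{proof}
Let $b^*$ attain the maximum in
\[
\kappa_k:=\max_{b\ne a_k^*}\frac{g_k(b,a^*_{-k})-g_k(a^*)}{m(b,a^*_{-k})-m(a^*)}.
\]
Then $a_k^*$ and $b^*$ are both best replies of $k$ to $a^*_{-k}$. Let $\alpha^1$ play $b^*$ with probability $1/(2+4C^2)$, and $a_k^*$ otherwise. Against either $\alpha^\iota$, a pure deviation of a player $i\ne k$ raises $m$ by at least $1/(2C)$. It remains to take $\kappa_i:=4C\max_a|g_i(a)|$ for $i\ne k$.
\end{proof}

\section{Repeated games with finitely many signals}\label{sect-finite}

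\begin{thm}\label{thm-finite}
In model (F), let Assumption \ref{assum-enf} hold. For every compact set $W\subset{\rm int}\,\W$ there is $r_0>0$ such that $W\subset\V(r,1)$ for all $r\le r_0$.
\end{thm}

\begin{proof}
We check the hypothesis of Proposition \ref{prop-DPP}. Let $\la_j>0$, and let $a$ maximize $\la\cdot g$. If $\la=e_j$, use one period with $x_j:=0$ and $x_i(y):=\beta_i(a)(y)$ for $i\ne j$. Then $a$ is an equilibrium, and $g_j(a)$ is attainable. Otherwise choose $k\ne j$ with $\la_k\ne0$. By Theorem \ref{thm-link} it suffices to construct reports, and tests of every level below $\la\cdot g(a)$.

{\it Step 1. Reports.} Choose $\psi:\Y\to(0,\infty)$ such that $m(a'):=\psi\cdot p_{a'}$ takes different values at profiles with different signal laws. This excludes only finitely many hyperplanes. Let $a^*$ minimize $m$. By Remark \ref{rem-basic} (ii), Lemma \ref{lem-channel} applies. Under $\si^\iota$ the profile $(\alpha^\iota,a^*_{-k})$ is played independently in each period. With $m_\iota:=m(\alpha^\iota,a^*_{-k})$, put
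\[
x_i':=-\kappa_i\sum_{t<T'}\delta^t\psi(y_t),\qquad\Phi:=\frac{\prod_{t<T'}\psi(y_t)}{m_1^{T'}-m_0^{T'}}.
\]
Part (i) of the lemma gives (R1). Part (ii) and successive conditioning give (R2). Since $m_1>m_0>0$, (R3) holds for large $T'$.

{\it Step 2. Tests.} Take $\beta_i,D,c_b,u$ from Lemma \ref{lem-split}. A test lasts one period and has $\pi=0$. Player $k$ plays $\theta$, which equals each $b\in D$ with probability $\eta>0$, and equals $a_k$ with probability $\eta_0:=1-|D|\eta$. Every other player $i$ plays $a_i$. With $L_b:=p_{a^b}/p_a$, set
\[
x_j:=\beta_j-u,\qquad x_i:=\beta_i\quad(i\ne j),\qquad
\zeta:=-\sum_{b\in D}c_b\Big[L_b(y)\1_{\{\theta=a_k\}}-\frac{\eta_0}\eta\1_{\{\theta=b\}}\Big].
\]
Then $\la\cdot x\equiv0$, so (T3) holds with the level $\la\cdot g(a)-O(\eta)$. Property (T1) holds for $k$ by Lemma \ref{lem-split} (ii). It holds for $i\ne j,k$ by part (i), once $\eta$ is small.

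If $j$ plays $a_j$, the posterior weights of $\theta=a_k$ and $\theta=b$ are proportional to $\eta_0$ and $\eta L_b(y)$. Hence $\phi=0$. Now let $j$ play any action $a_j'$, and put $a':=(a_j',a_{-j})$. Since $u=\sum_bc_b(L_b-1)$,
\[
-\E[\zeta]=\eta_0\sum_{b\in D}c_b\big(L_b\cdot p_{a'}-1\big)=\eta_0\,u\cdot p_{a'}.
\]
Consequently
\[
V_j-\E[\zeta]=\eta_0\big[g_j(a')+\beta_j\cdot p_{a'}\big]+O(\eta).
\]
For small $\eta$ this has a strict maximum at $a_j'=a_j$, by Lemma \ref{lem-split} (i). Fix such an $\eta$. Since $\phi$ is bounded and vanishes when $a_j'=a_j$, (T2) holds with a large $C$.
\end{proof}

\begin{rem}
Static equilibria were used only for the directions $\la\le0$, in Step 1 of Proposition \ref{prop-DPP}. There one may instead use any one period block. Let $\ell^*(\la)$ be the supremum of the levels of such blocks, which is the score of \cite{FL}. The same proof gives Theorem \ref{thm-finite} with $\W$ replaced by the possibly larger set
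\[
\big\{v\in{\rm co}\,g(A):\ \la\cdot v\le\ell^*(\la)\mbox{ for all unit vectors }\la\le0\big\}.
\]
So in every other direction, private strategies relax the constraint of \cite{FL} to feasibility.
\end{rem}

\section{A model with Brownian signals and frequent actions}\label{sect-Brown}

We now turn to model (B). We add a generic condition on $g$, which will be used only in the directions $\la=e_j$.

\begin{assum}\label{assum-top}
For each $j$, the maximum of $g_j$ over $A$ is attained at a profile $a$ at which $a_j$ is the unique static best reply to $a_{-j}$.
\end{assum}

\begin{thm}\label{thm-Brown}
In model (B), let Assumptions \ref{assum-enf} and \ref{assum-top} hold. For every compact set $W\subset{\rm int}\,\W$ there are $r_0,\D_0>0$ such that $W\subset\V(r,\D)$ for all $r\le r_0$ and all $\D\le\D_0$.
\end{thm}

The new difficulty is that transfers and scores must stay bounded while the number of periods in a block tends to infinity. We therefore stop each test and each report at a stopping time $\tau$ of the signals. From period $\tau$ until the end of that test or report, the players repeat a fixed static equilibrium, with payoff $g^0$, and the signals are ignored. In a block of length $T$ we write
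\[
\Omega_\tau:=\sum_{\tau\le t<T}\omega_t.
\]
We shall use that, by summation by parts, $|\sum_{t<\tau}\delta^tv_t|\le\max_{s\le\tau}|\sum_{t<s}v_t|$ for any vectors $v_t$.

\subsection{The reports}

\begin{prop}\label{prop-report}
In model (B), every player $k$ can report.
\end{prop}

\begin{proof}
Choose a unit vector $e$ such that $v\mapsto e\cdot v$ is injective on $\mu(A)$, and let $a^*$ minimize $e\cdot\mu$. Let $s_t\in\{-1,1\}$ be the sign of $e\cdot(y_t-\D\mu(a^*))$. Let $m(a)$ be the expectation of $s_t/\sqrt\D$ under $p_a$. Then
\[
m(a^*)=0,\qquad m(a)\to\sqrt{2/\pi}\;e\cdot\big(\mu(a)-\mu(a^*)\big)\quad\mbox{as }\D\to0.
\]
By Remark \ref{rem-basic} (ii), Lemma \ref{lem-channel} applies for small $\D$, with constants independent of $\D$.

Fix a large number $M$. Put $T':=\lceil M/\D\rceil$ and $Z_t:=\sqrt\D\sum_{l<t}s_l$, and define
\[
\tau:=T'\wedge\min\{t:|Z_t|\ge M^{2/3}\},\qquad E:=\{Z_\tau\ge M^{2/3}\}.
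\]
Under $\si^\iota$ the profile $(\alpha^\iota,a^*_{-k})$ is played independently in each period $t<\tau$. Let $f_i^\iota$ be the value of $g_i-\kappa_im$ at this profile, and let $\Gamma:=\max_{i,\iota}|g_i^0-f_i^\iota|$. The transfers are
\begin{align*}
x_k'&:=-\kappa_k\sqrt\D\sum_{t<\tau}\delta^ts_t+\big(g_k(a^*)-g_k^0\big)\Omega_\tau,\\
x_i'&:=-\kappa_i\sqrt\D\sum_{t<\tau}\delta^ts_t+\Gamma\,\Omega_\tau\big(\1_{E^c}-\1_E\big),\qquad i\ne k.
\end{align*}
They are bounded uniformly in $(r,\D)$.

By Lemma \ref{lem-channel} (i), player $k$ gets at most $g_k(a^*)S_{T'}$, and both $\si_k^0$ and $\si_k^1$ attain this. Similarly, against $\si^\iota_{-i}$, a player $i\ne k$ gets at most
\begin{equation}\label{reportbound}
f_i^\iota S_{T'}+(g_i^0-f_i^\iota+\Gamma)\,\E[\Omega_\tau\1_{E^c}]+(g_i^0-f_i^\iota-\Gamma)\,\E[\Omega_\tau\1_E],
\end{equation}
with equality if she conforms. As functions of $(s_0,\dots,s_{T'-1})$, the variables $\1_E$ and $\Omega_\tau\1_E$ are nondecreasing, and $\Omega_\tau\1_{E^c}$ is nonincreasing. By Lemma \ref{lem-channel} (ii), a deviation can only increase the conditional probability that $s_t=1$ for $t<\tau$. So the signs under any deviation can be coupled to dominate, before $\tau$, an i.i.d.\ sequence with the law produced by conforming. Hence conforming maximizes \eqref{reportbound} and minimizes the probability of $E$. This proves (R1), and also (R2) for every positive multiple $\Phi$ of $\1_E$.

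Under $\si^\iota$, the process $Z$ agrees up to $\tau$ with a random walk. Its drift per period is $0$ if $\iota=0$, and at least $\D/C'$ if $\iota=1$. By Kolmogorov's inequality, the centered walk stays in $(-M^{2/3},M^{2/3})$ up to $T'$ with probability at least $1-(M+1)M^{-4/3}$. Suppose $M/C'\ge2M^{2/3}$. On this event $E$ fails if $\iota=0$ and occurs if $\iota=1$. So for large $M$, (R3) holds with
\[
\Phi:=\frac{\1_E}{\PP^{\si^1}(E)-\PP^{\si^0}(E)}.\qedhere
\]
\end{proof}

\subsection{The tests}

Player $k$ has to be exactly indifferent, so we need a bounded substitute for the signal that has exactly the same mean. The next lemma is proved in the Appendix.

\begin{lem}\label{lem-xi}
For small $\D$ there is a Borel function $\xi:\R^d\to\R^d$ such that $\int\xi\,dp_a=\D\mu(a)$ for all $a\in A$, and $|\xi(y)-y\1_{\{|y|\le1\}}|\le\D$ for all $y$.
\end{lem}

\begin{prop}\label{prop-test}
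In model (B), let $\la,j,k,a$ be as in Lemma \ref{lem-split}. Then tests of every level $\ell<\la\cdot g(a)$ exist.
\end{prop}

\begin{proof}
After shifting the signals we may assume $\mu(a)=0$, so that $\nu=\mu$. Take $\beta_i,D,c_b,u$ from Lemma \ref{lem-split}. Let $c_0>0$ be a lower bound for the margins of the unique maximizers in Assumption \ref{assum-enf} and in Lemma \ref{lem-split} (i). We shall choose $h\in(0,1/8]$, then $\eta>0$, and then $r_0$ and $\D_0\le h$. Constants $C$ depend only on the game, $\la$ and $a$.

{\it Step 1. The strategies.} Put $T:=\lceil h/\D\rceil$, $K:=h^{1/3}$, $Y_t:=\sum_{l<t}y_l$, and
\[
\tau:=T\wedge\min\{t:|Y_t|\ge K\}.
\]
Then $h\le T\D\le2h$ and $\delta^T\ge1/2$. Player $k$ draws $\theta$ once. It equals each $b\in D$ with probability $\eta$, and equals $a_k$ with probability $\eta_0:=1-|D|\eta$. The profile $a^\theta$ is played in all periods $t<\tau$. We write $\PP^0,\E^0$ for conditioning on $\theta=a_k$, and $\PP^b,\E^b$ for conditioning on $\theta=b\in D$.

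For $a'\in A$ and $\beta\in\R^d$ define
\[
X_i(a',\beta):=\sum_{t<\tau}\delta^t\beta\cdot\big(\xi(y_t)-\D\mu(a')\big)+\big(g_i(a')-g_i^0\big)\Omega_\tau.
\]
Among $y_0,\dots,y_{\tau-1}$, all but the last have norm below $2K\le1$. Hence $|X_i(a',\beta)|\le C(1+|\beta|)$.

Suppose the opponents of $i$ play $a'_{-i}$ before $\tau$, and $i$ receives $X_i(a',\beta)$. By Lemma \ref{lem-xi} her payoff is at most
\begin{equation}\label{contract}
g_i(a')S_T+\E\sum_{t<\tau}\omega_t\Big[g_i(\ba_t)-g_i(a')+\beta\cdot\big(\mu(\ba_t)-\mu(a')\big)\Big],
\end{equation}
with equality if she follows the static equilibrium from $\tau$ on.

{\it Step 2. Transfers, charges and the score.} Let $\Psi:\R^d\to[0,1]$ be smooth, with $\Psi(0)=0$, $\Psi(z)=1$ for $|z|\ge K$, $|\nabla\Psi|\le C/K$ and $|\nabla^2\Psi|\le C/K^2$. Put
\[
\mathcal D(z):=\int\Psi(z+y)\,p_a(dy)-\Psi(z),\qquad
Q:=\frac{2h|g(a)-g^0|}{\la_j}\Big[\Psi(Y_\tau)-\sum_{t<\tau}\mathcal D(Y_t)\Big].
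\]
Note that $|\mathcal D|\le C\D/K^2$. The term $Q$ will pay for the compensation due after an early stop. The transfers are
\[
x_j:=X_j(a,\beta_j-u)-Q,\qquad x_i:=X_i(a,\beta_i)\quad(i\ne j).
\]
By Lemma \ref{lem-split} (iii), and because $\Omega_\tau\le2h\Psi(Y_\tau)$,
\begin{equation}\label{budget}
\la\cdot x=\la\cdot\big(g(a)-g^0\big)\Omega_\tau-\la_jQ\le Ch^2/K^2=Ch^{4/3}.
\end{equation}

If $\theta=a_k$, set $\pi:=0$. If $\theta=b\in D$, set $\pi_k:=0$ and
\[
\pi_i:=x_i-X_i\big(a^b,\beta_i(a^b)\big)+C_i,\qquad i\ne k.
\]
The constants $C_i$ are chosen large, first for $i\ne j$ and then for $j$, so that $\pi\in\mathcal C$.

Finally, let $L_{b,t}:=\exp\big(\mu(a^b)\cdot Y_t-\frac12|\mu(a^b)|^2t\D\big)$, $L_b:=L_{b,\tau}$ and $G:=\{|Y_\tau|\le1\}$. The score is
\[
\zeta:=-\1_G\sum_{b\in D}c_b\Big[L_b\1_{\{\theta=a_k\}}-\frac{\eta_0}\eta\1_{\{\theta=b\}}\Big],
\]
and $|\zeta|\le C/\eta$.

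{\it Step 3. Proof of (T1) and (T3).} By \eqref{contract} and Lemma \ref{lem-split} (ii), player $k$ gets at most $g_k(a)S_T$, and she gets this amount for each value of $\theta$. A player $i\ne j,k$ has the net transfer $X_i(a,\beta_i)$ if $\theta=a_k$, and $X_i(a^b,\beta_i(a^b))-C_i$ if $\theta=b$. By \eqref{contract} she would conform even if she knew $\theta$. This proves (T1).

Under $\si$ we have $\E^0[Q]=0$, and hence $|V(\si)-S_Tg(a)|\le C\eta$. Since $S_T\ge h/2$, \eqref{budget} gives (T3) with the level
\[
\la\cdot g(a)-C\big(h^{1/3}+\eta/h\big).
\]
This exceeds $\ell$ when $h$, and then $\eta$, are small.

{\it Step 4. The payoff of player $j$.} Fix a pure strategy $\tilde\si_j$, and put $\tilde\si:=(\tilde\si_j,\si_{-j})$. Let $R$ be $\D$ times the number of periods $t<\tau$ in which $j$ does not play $a_j$. We claim that
\begin{equation}\label{loss}
V_j(\tilde\si)-\E[\zeta]\le V_j(\si)-\frac{c_0}4\E[R].
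\end{equation}
Under $\PP^0$ we have $\mu(\ba_t)=0$ in each period $t<\tau$ in which $j$ conforms. The bound on $\nabla\Psi$ then gives $|\E^0[Q]|\le C(h/K)\E^0[R]$. Apply \eqref{contract} for each value of $\theta$, and use $\omega_t\ge\D/2$. We get
\begin{equation}\label{Vj}
V_j(\tilde\si)\le V_j(\si)-\frac{c_0}2\E[R]-\eta_0\,\E^0\sum_{t<\tau}\omega_t\,u\cdot\mu(\ba_t)+Ch^{2/3}\E[R].
\end{equation}

The score cancels the sum in \eqref{Vj}. To see this, write
\begin{equation}\label{Ezeta}
-\E[\zeta]=\eta_0\sum_{b\in D}c_b\big(\E^0[L_b]-1-\epsilon_b\big),\qquad\epsilon_b:=\E^0[L_b\1_{G^c}]-\PP^b(G^c).
\end{equation}
We have
\[
\E^0[L_b]-1=\E^0\sum_{t<\tau}L_{b,t}\big(e^{\D\mu(a^b)\cdot\mu(\ba_t)}-1\big).
\]
Only the periods in which $j$ deviates contribute to this sum, and $|L_{b,t}-\delta^t|\le CK$ for $t<\tau$. Hence
\begin{equation}\label{EL}
\Big|\sum_{b\in D}c_b\big(\E^0[L_b]-1\big)-\E^0\sum_{t<\tau}\omega_t\,u\cdot\mu(\ba_t)\Big|\le Ch^{1/3}\E^0[R].
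\end{equation}

It remains to bound $\epsilon_b$. On $\{R=0\}$, the variable $L_b$ is the density of $\PP^b$ with respect to $\PP^0$ for the signals before $\tau$. So this event contributes nothing to $\epsilon_b$. Next, $G^c$ requires $|y_{\tau-1}|>1/2$. At the start of any period $t<\tau$, and for any value of $\theta$, the conditional expectation of $(1+L_{b,t+1})\1_{\{|y_t|>1/2\}}$ is at most $Ce^{-1/(C\D)}$. Sum this over the periods from the first deviation on. Since $R\ge\D$ on $\{R>0\}$, we obtain for small $\D$
\begin{equation}\label{eps}
|\epsilon_b|\le CTe^{-1/(C\D)}\big(\PP^0+\PP^b\big)(R>0)\le\D\big(\E^0[R]+\E^b[R]\big).
\end{equation}
By \eqref{Vj}--\eqref{eps},
\[
V_j(\tilde\si)-\E[\zeta]\le V_j(\si)-\Big(\frac{c_0}2-Ch^{1/3}-\frac{C\D}\eta\Big)\E[R].
\]
This gives \eqref{loss} when $h$ and $\D_0/\eta$ are small.

{\it Step 5. Proof of (T2).} The signals from period $\tau$ on carry no information on $\theta$. Let $\mu_t^0$ and $\mu_t^b$ be the values of $\mu(\ba_t)$ for $\theta=a_k$ and $\theta=b$, given the action actually taken by $j$. Her log-likelihood ratio of $\theta=b$ against $\theta=a_k$ is
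\[
\sum_{t<\tau}\Big[(\mu_t^b-\mu_t^0)\cdot y_t-\frac\D2\big(|\mu_t^b|^2-|\mu_t^0|^2\big)\Big]=:\log L_b+M_b.
\]
Only the periods in which $j$ deviates contribute to $M_b$. Given $\theta$, it is the sum of a martingale term, with second moment at most $C\E[R\,|\,\theta]$, and a term bounded by $CR$. Since $R\le1$, we get $\E[M_b^2]\le C\E[R]$.

The posterior weights of $\theta=a_k$ and $\theta=b$ are proportional to $\eta_0$ and $\eta L_be^{M_b}$. If all $M_b$ vanish, the posterior mean of $\zeta$ is zero. In particular $\phi=0$ under $\si$. In general, the posterior probabilities have partial derivatives bounded by $1$ with respect to the variables $M_b$. Thus
\[
|\phi|\le\frac C\eta\sum_{b\in D}|M_b|,\qquad\E[\phi^2]\le\frac C{\eta^2}\E[R].
\]
Together with \eqref{loss}, this proves (T2), with a constant that depends on $h$ and $\eta$ but not on $(r,\D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Brown}]
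Let $\la$ be a unit vector with $\la_j>0$. If $\la=e_j$, take $a$ from Assumption \ref{assum-top} and any $k\ne j$. Otherwise let $a$ maximize $\la\cdot g$, and take $k\ne j$ with $\la_k\ne0$. By Propositions \ref{prop-report} and \ref{prop-test} and Theorem \ref{thm-link}, every $\ell<\la\cdot g(a)$ is attainable in direction $\la$. Now apply Proposition \ref{prop-DPP}.
\end{proof}

\begin{rem}\label{rem-global}
It matters that $\theta$ selects a whole path of actions, over a time $h$ that does not shrink with $\D$. If $\theta$ were drawn afresh in each period, as in Section \ref{sect-finite}, there would be $1/\D$ scores of order one per unit of time. The product in \eqref{Pi} would then not be bounded uniformly in $\D$.
\end{rem}

\section{Appendix}

\subsection{Some examples}

In the first example the limit of the set value is identified exactly, and it differs from the one for public strategies.

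\begin{eg}\label{eg-partner}
Let $A_i=\{0,1\}$, $|a|:=\sum_ia_i$, and $g_i(a):=B|a|-a_i$, where $1/N<B<1$. In model (F), let $\Y=\{0,1\}$ and $p_a(1)=q_{|a|}$, with $0<q_0<\dots<q_N<1$. In model (B), let $d=1$ and $\mu(a)=|a|$. Both assumptions hold.

The only static equilibrium payoff is $0$, and each player can guarantee $0$. Hence $\V(r,\D)\subset\W={\rm co}\,g(A)\cap\R^N_+$. The map $g$ is linear and invertible, so $g(\frac12,\dots,\frac12)\in{\rm int}\,\W$. Therefore $\V(r,\D)$ converges to $\W$ in the Hausdorff distance, as $r\to0$ in model (F), and as $(r,\D)\to(0,0)$ at any relative speed in model (B). In particular, the best total payoff tends to the efficient level $N(NB-1)$.

For comparison we recall the argument of \cite{RMM} in model (F). Let $\bar w$ be the supremum of the total payoff over perfect public equilibria. In such an equilibrium, either some player surely plays $0$ in the first period, or every player plays $1$ with positive probability. In the second case the continuation values satisfy $\delta[w_i(1)-w_i(0)]\ge(1-\delta)(1-B)$ for all $i$, while the signal $0$ has probability at least $1-q_N$. So for every $r$,
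\[
\bar w\le N(NB-1)-\min\big\{NB-1,\ N(1-B)(1-q_N)\big\}.
\]
\end{eg}

The second example is a version of the oligopoly of \cite{SS1} with finitely many output levels.

\begin{eg}\label{eg-Cournot}
In model (B), let each $A_i$ be a finite subset of $[0,1]$ that contains $0$, $\frac1{N+1}$ and $\frac12$. Let $d=1$, $\mu(a):=1-\sum_ia_i$ and $g_i(a):=a_i\mu(a)$, so that $y_t/\D$ is the price. Assumption \ref{assum-enf} holds with $\beta_i(a):=\mu(a)-a_i$, by strict concavity. Assumption \ref{assum-top} holds with $a_j=\frac12$ and $a_{-j}=0$.

The set $\W$ contains all $v$ with $v_i\ge(N+1)^{-2}$ for every $i$ and $\sum_iv_i\le\frac14$, and this set has interior points. So patient firms can share almost the whole monopoly profit, however short the periods are. The thresholds $r_0,\D_0$ depend on the sets $A_i$.
\end{eg}

The last example shows that minmax threats cannot replace Nash threats in Theorem \ref{thm-finite}. The obstruction is of the kind studied by Renault-Tomala \cite{RT}: the deviator is unknown, and the suspects cannot all be punished at once.

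\begin{eg}\label{eg-minmax}
Let $N=3$ and $A_i=\{0,1\}$, with indices taken modulo $3$. Put $g_i(a):=0$ if $(a_{i+1},a_{i+2})=(0,1)$, and $g_i(a):=a_i$ otherwise. In model (F), let $p_a$ be one of two different laws, according to the parity of $\sum_ia_i$. Individual full rank holds, and all minmax payoffs are $0$. Since $g(A)$ contains $0,e_1,e_2,e_3$, the point $(\frac16,\frac16,\frac16)$ is interior to the set of feasible and individually rational payoffs.

However, every Nash equilibrium $\si$ satisfies $\sum_iJ_i(\si)\ge1$. Indeed, let player $i$ run $\si_i$ privately, as if she followed it, while actually playing independent fair coins. The parity is then a fair coin in each period. So the law of the sequence of profiles prescribed by $\si$ is the same for $i=1,2,3$. In a given period the deviator expects $\frac12$, unless the prescribed profile has $(a_{i+1},a_{i+2})=(0,1)$. For each profile this happens for at most one $i$. Hence the payoffs of the three deviations add up to at least $1$.
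\end{eg}\subsection{A technical proof}

\begin{proof}[Proof of Lemma \ref{lem-xi}]
Let $n:=|\mu(A)|$, and choose a unit vector $e$ such that $v\mapsto e\cdot v$ is injective on $\mu(A)$. For $v\in\mu(A)$, let $\E_v$ be the expectation when $y$ is Gaussian with mean $\D v$ and covariance $\D I_d$. Put $z_v:=\exp({\rm i}\D\,e\cdot v)$. Then
\[
\E_v\big[\exp(l^2\D/2+{\rm i}\,l\,e\cdot y)\big]=z_v^l,\qquad l=0,\dots,n-1.
\]
For small $\D$ the points $z_v$ are at mutual distance at least $\D/C$. Let $\sum_{l<n}c_{v,l}z^l$ be the Lagrange polynomial that equals $1$ at $z_v$ and $0$ at the other points. Its coefficients are bounded by $C\D^{-n}$. So the functions
\[
\chi_v(y):={\rm Re}\sum_{l<n}c_{v,l}\exp(l^2\D/2+{\rm i}\,l\,e\cdot y)
\]
satisfy $|\chi_v|\le C\D^{-n}$ and $\E_{v'}[\chi_v]=\1_{\{v=v'\}}$. Define
\[
\xi(y):=y\1_{\{|y|\le1\}}+\sum_{v\in\mu(A)}\E_v\big[y\1_{\{|y|>1\}}\big]\,\chi_v(y).
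\]
Then $\E_v[\xi]=\D v$ for every $v\in\mu(A)$. The sum is bounded by $C\D^{-n}e^{-1/(C\D)}$, which is at most $\D$ for small $\D$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMP} Abreu, D.; Milgrom, P.; and Pearce, D., {\it Information and timing in repeated partnerships}, {\sl Econometrica}, 59 (1991), 1713--1733.

\bibitem{APS} Abreu, D.; Pearce, D.; and Stacchetti, E., {\it Toward a theory of discounted repeated games with imperfect monitoring}, {\sl Econometrica}, 58 (1990), 1041--1063.

\bibitem{BF} Bernard, B. and Frei, C., {\it The folk theorem with imperfect public information in continuous time}, {\sl Theoretical Economics}, 11 (2016), 411--453.

\bibitem{CZ1} Chan, J. and Zhang, W., {\it Approximate efficiency in repeated games with side-payments and correlated signals}, {\sl J. Econom. Theory}, 165 (2016).

\bibitem{CZ2} Chan, J. and Zhang, W., {\it Self-evident events and the value of linking}, {\sl J. Econom. Theory}, (2023).

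\bibitem{Compte} Compte, O., {\it Communication in repeated games with imperfect private monitoring}, {\sl Econometrica}, 66 (1998), 597--626.

\bibitem{FRZ} Feinstein, Z.; Rudloff, B.; and Zhang, J., {\it Dynamic set values for nonzero-sum games with multiple equilibriums}, {\sl Math. Oper. Res.}, 47 (2022), 616--642.

\bibitem{FGHS} Fong, K.; Gossner, O.; H\"orner, J.; and Sannikov, Y., {\it Efficiency in a repeated prisoners' dilemma with imperfect private monitoring}, working paper, (2011).

\bibitem{FL} Fudenberg, D. and Levine, D. K., {\it Efficiency and observability with long-run and short-run players}, {\sl J. Econom. Theory}, 62 (1994), 103--135.

\bibitem{FLM} Fudenberg, D.; Levine, D. K.; and Maskin, E., {\it The folk theorem with imperfect public information}, {\sl Econometrica}, 62 (1994), 997--1039.

\bibitem{IZ} \.{I}\c{s}eri, M. and Zhang, J., {\it Set values for mean field games}, arXiv preprint (2021); {\sl Trans. Amer. Math. Soc.}, (2024).

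\bibitem{Kandori} Kandori, M., {\it Randomization, communication, and efficiency in repeated games with imperfect public monitoring}, {\sl Econometrica}, 71 (2003), 345--353.

\bibitem{KM} Kandori, M. and Matsushima, H., {\it Private observation, communication and collusion}, {\sl Econometrica}, 66 (1998), 627--652.

\bibitem{KO} Kandori, M. and Obara, I., {\it Efficiency in repeated games revisited: the role of private strategies}, {\sl Econometrica}, 74 (2006), 499--519.

\bibitem{Obara} Obara, I., {\it Folk theorem with communication}, {\sl J. Econom. Theory}, 144 (2009), 120--134.

\bibitem{RMM} Radner, R.; Myerson, R.; and Maskin, E., {\it An example of a repeated partnership game with discounting and with uniformly inefficient equilibria}, {\sl Rev. Econom. Stud.}, 53 (1986), 59--69.

\bibitem{Rahman} Rahman, D., {\it The power of communication}, {\sl Amer. Econom. Rev.}, 104 (2014), 3737--3751.

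\bibitem{RO} Rahman, D. and Obara, I., {\it Mediated partnerships}, {\sl Econometrica}, 78 (2010), 285--308.

\bibitem{RT} Renault, J. and Tomala, T., {\it Communication equilibrium payoffs in repeated games with imperfect monitoring}, {\sl Games Econom. Behav.}, 49 (2004), 313--344.

\bibitem{SS1} Sannikov, Y. and Skrzypacz, A., {\it Impossibility of collusion under imperfect monitoring with flexible production}, {\sl Amer. Econom. Rev.}, 97 (2007), 1794--1823.

\bibitem{SS2} Sannikov, Y. and Skrzypacz, A., {\it The role of information in repeated games with frequent actions}, {\sl Econometrica}, 78 (2010), 847--882.

\bibitem{Sekiguchi} Sekiguchi, T., {\it Efficiency in repeated prisoner's dilemma with private monitoring}, {\sl J. Econom. Theory}, 76 (1997), 345--361.

\bibitem{Sugaya} Sugaya, T., {\it Folk theorem in repeated games with private monitoring}, {\sl Rev. Econom. Stud.}, 89 (2022), 2201--2256.

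\bibitem{SW} Sugaya, T. and Wolitzky, A., {\it Monitoring versus discounting in repeated games}, {\sl Econometrica}, 91 (2023), 1727--1761.

\end{thebibliography}
\end{document}
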